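\documentclass[11pt]{article}
\usepackage{amssymb,amsmath}
\usepackage{natbib}
\newtheorem{theorem}{\sc Theorem}
\newtheorem{lemma}{\sc Lemma}
\newtheorem{definition}{\sc Definition}
\newtheorem{assumption}{\sc Assumption}
\newenvironment{proof}{\noindent{\bf Proof:}}{\hfill$\Box$\medskip}
\newcommand{\I}{{\mathbf I}}
\newcommand{\J}{{\mathbf J}}
\newcommand{\Z}{{\mathbf Z}}
\newcommand{\ep}{\epsilon}

\begin{document}

\title{\bf Recursive Equilibria Do Not Exist Generically}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study exchange economies with one good, one Lucas tree that cannot be sold short, and finitely many Markovian shocks. Agents are infinitely lived or belong to overlapping generations. We construct an open set of such economies in which no recursive equilibrium exists from any initial condition. In these economies, no equilibrium price is a function of any finite number of lags of portfolios and shocks, even if small errors in the Euler equations are allowed. The result holds with identical CRRA preferences, for every degree of risk aversion and every discount factor. Any such economy with at least eight infinitely lived agents, or with lives of at least eight periods, can be moved into an open set of this kind by adding arbitrarily rare shocks. As an application, we show that the forecast errors in uniformly self-justified equilibria can be bounded away from zero over all choices of basis functions.
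\end{abstract}

\section{Introduction}

Quantitative work on dynamic economies with heterogeneous agents usually looks for a recursive equilibrium, in which prices and choices are functions of the current shock and the beginning-of-period portfolios. Such an equilibrium need not exist. The difficulty, identified by \cite{hellwig}, is that two histories can lead to the same state and yet require different continuation equilibria. \cite{ks02} give an example with infinitely lived agents, and \cite{kp04} give examples with overlapping generations (OLG).

There has been good reason to regard these examples as accidents. \cite{cs08} show that the known OLG examples are not robust, and \cite{cs10,cs12} prove that recursive equilibria exist generically in smooth OLG economies with enough heterogeneity within cohorts. Their theorems cover neither infinitely lived agents nor occasionally binding constraints, two standard features of applied models. To our knowledge, it has remained open whether generic existence holds in the asset pricing model with short-sale constraints of \cite{dgmm} and \cite{ks02}, or in its OLG counterpart. The answer matters for the proposal of \cite{ks21} to replace rational expectations by uniformly self-justified equilibria (USJE), which is motivated in part by non-existence.

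This paper answers the question in the negative and makes four contributions. First, we exhibit an open set of economies without a recursive equilibrium. The failure occurs from every initial condition, for policies of any regularity, and with any amount of additional heterogeneity. Second, no finite number of lagged states repairs it. Third, it does not rest on unusual preferences or frequent events: all agents may have the same logarithmic utility, and the shocks responsible can be appended to a given economy with arbitrarily small long-run frequency. Fourth, in these economies the error of a USJE cannot be driven to zero by enlarging the set of forecasting functions.

The mechanism is as follows. Along a particular sequence of shocks, a ``dealer'' holds the entire tree, so that portfolios carry no information. At each date there is a side branch on which the market has a high-price, a low-price and an intermediate equilibrium. The current price reflects which of them is expected. Suppose that today's price is low and that tomorrow's is not expected to be high. Then a certain agent, a ``guard'', buys some of the tree and carries his wealth into tomorrow's side branch. There it eliminates all but the high-price equilibrium, contradicting the expectation. A low price must therefore be followed by a high one, and the guard stays out of the market. A second guard makes a high price be followed by a low one. Prices thus remember the parity of the number of periods since the sequence began. This memory is enforced by trades that never take place. Since they are deterred by strict inequalities, it survives all small perturbations.

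Several other results are related. \cite{santos} shows that continuous Markov equilibria can fail to exist in economies with distortions, and \cite{krebs} rules out recursive equilibria on compact state spaces in which constraints never bind. We impose neither continuity nor slack constraints. It is known that short histories of the exogenous shocks alone are generically insufficient (\cite{spear}, \cite{cs07}); our histories also contain all portfolios. The result therefore also limits the uniform accuracy of methods that condition on truncated histories, such as that of \cite{az25}. On the positive side, equilibria have a Markovian representation once the previous period's prices and allocations are added to the state (\cite{dgmm}, \cite{kp04}), and \cite{bkk} obtain recursive equilibria with suitable atomless shocks. Our construction borrows two familiar effects: the asset is priced by whoever values it most (\cite{hk}), and its price can depend on the cash of its natural buyer (\cite{ag}). Assembling an economy from small gadgets is a method familiar from complexity results for markets (e.g., \cite{cpy}).

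Section~\ref{sec:model} describes the model and states the main theorem. Section~\ref{sec:proof} proves it. Section~\ref{sec:olg} applies it to forecasting in OLG economies, and Section~\ref{sec:con} concludes.

\section{A Markovian economy with a single tree}
\label{sec:model}

Shocks follow a Markov chain with transition matrix $\pi$ on a finite set $\Z$. A node $n$ is a finite history of shocks, and $nz'$ is its immediate successor with shock $z'$.

\subsection{The economy}

To treat both demographic structures at once, we assign the agents alive at a date to a finite set $\I$ of \emph{positions}. An agent in position $h$ is in position $h^+$ one period later. The set $\I$ is a disjoint union of singletons with $h^+=h$, which are infinitely lived agents, and of chains $\{1,\ldots,A\}$ with $h^+=h+1$ for $h<A$, which are the ages of one type of finitely lived agent. The set of traders, $\J$, consists of all positions except the last one of each chain.

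Agents maximize time-separable expected utility. Position $h$ has Bernoulli utility $u_h$, a one-period discount factor $\beta_h$, and an endowment $e_h(z)$ of the single good. A tree in unit net supply pays the dividend $d(z)$ and cannot be sold short.

A \emph{feasible process} specifies at each node a price $q\ge0$, holdings $\theta_h\ge 0$ that sum to one and vanish outside $\J$, and consumption
\begin{equation}
\label{budget}
c_h=e_h(z)+\theta^-_h\,(q+d(z))-\theta_h\,q>0 .
\end{equation}
Here $\theta^-_{h^+}(nz')=\theta_h(n)$, newborn agents have $\theta^-_h=0$, and the initial holdings are non-negative and sum to one. The \emph{state} is $s=(\theta^-,z)$. A competitive equilibrium is a feasible process in which all agents optimize. Such equilibria are obtained by standard truncation arguments (see \cite{dgmm} and \cite{ks03}); the issue here is whether they can be described by the state.

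The \emph{valuation} of $h\in\J$ at a node $n$ with shock $z$ is
$$
v_h(n)=\beta_h\sum_{z'\in\Z}\pi(z'|z)\,\big(q(nz')+d(z')\big)\,\frac{u'_{h^+}(c_{h^+}(nz'))}{u_h'(c_h(n))}.
$$

\begin{definition}
For $\eta\ge0$, an $\eta$-equilibrium is a feasible process such that, at all nodes and for all $h\in\J$,
\begin{equation}
\label{euler}
v_h\le(1+\eta)q,\qquad\mbox{and}\qquad q\le(1+\eta)v_h\ \mbox{ if }\theta_h>0,
\end{equation}
and such that $\theta_h\,q\,u_h'(c_h)$ is bounded over all nodes and positions.
\end{definition}

This allows relative errors in the Euler equations. However, an agent whose valuation is well below the price may not hold even a tiny amount of the tree. The existence results for approximate Markov equilibria in \cite{ks03} and \cite{kp04} concern other notions of approximation.

\begin{definition}
A process has memory $\ell\ge0$ if its price is the same at any two nodes, of dates at least $\ell$, whose last $\ell+1$ states coincide.
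\end{definition}

A recursive equilibrium, on any state space that is invariant under its transition, generates a competitive equilibrium with memory $0$.

\subsection{Assumptions}

\begin{assumption}
\label{ass1}
Each $u_h$ is continuously differentiable on $(0,\infty)$, strictly increasing and strictly concave, with $u_h'(c)\to\infty$ as $c\to0$. Each $\beta_h$ lies in $(0,1)$. All endowments, dividends and transition probabilities are strictly positive.
\end{assumption}

For given $\I$ and $\Z$, an \emph{economy} is a list $(u,\beta,e,d,\pi)$ satisfying Assumption~\ref{ass1}. Economies converge if $(\beta,e,d,\pi)$ converges and the marginal utilities converge uniformly on compact subsets of $(0,\infty)$. A set that is open in this sense is also open in the finer topologies used for smooth utilities.

Every competitive equilibrium is a $0$-equilibrium. Conditions (\ref{euler}) are then the first-order conditions. For the boundedness requirement, let $Y$ be an upper bound on aggregate resources and $\underline e>0$ a lower bound on endowments. An agent can scale down all his holdings from a node onward by the factor $1-\lambda$. This raises current consumption by $\lambda\theta_hq$ and replaces each later consumption $c$ by $(1-\lambda)c+\lambda e$. By concavity, the loss at each later date is at most $\lambda\max_k(u_k(Y)-u_k(\underline e))$. Discounting and letting $\lambda\to0$ gives a uniform bound on $\theta_hq\,u_h'(c_h)$.

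\begin{assumption}
\label{ass2}
$\I$ contains at least eight infinitely lived agents, or at least one chain of length $A\ge8$.
\end{assumption}

There may be any number of further agents and types.

\subsection{Robust non-existence}

\begin{theorem}
\label{thm1}
Let Assumption~\ref{ass2} hold, and fix $\gamma>0$, $\beta\in(0,1)$ and $\kappa>0$. Let $\Z_0$ be a finite, possibly empty, set of shocks with positive endowments and dividends and a transition matrix $\pi_0$. There are a set $\Z_*$ of $27$ further shocks, an open set ${\mathbf O}$ of economies on $\Z=\Z_0\cup\Z_*$, and numbers $\eta,\Delta>0$ with the following properties.
\begin{enumerate}
\item Take any economy in ${\mathbf O}$, any $\eta$-equilibrium from any initial condition, any node $n$, and any $\ell\ge0$. There are two nodes following $n$ whose last $\ell+1$ states coincide and whose prices differ by more than $\Delta$. In particular, no competitive equilibrium has finite memory, and there is no recursive equilibrium.
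\item The set ${\mathbf O}$ contains an economy with $u_h'(c)=c^{-\gamma}$ and $\beta_h=\beta$ for all $h$. If $\Z_0\neq\emptyset$, this economy has the given endowments and dividends on $\Z_0$, its transition probabilities on $\Z_0$ are within $\kappa$ of $\pi_0$, and the stationary probability of $\Z_*$ is below $\kappa$.
\end{enumerate}
\end{theorem}

Thus the economies with a recursive equilibrium are not dense. For fixed CRRA preferences, they do not have full Lebesgue measure in $(e,d,\pi)$ either. The same set ${\mathbf O}$ and the same gap $\Delta$ serve for all $\ell$.

\section{An economy with infinite memory}
\label{sec:proof}

The proof has two parts. We first construct a \emph{limit economy}, in which some dividends and probabilities are zero, and show that its prices must alternate. We then use compactness to pass this conclusion to all nearby economies.

\subsection{The limit economy}

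All positions have $u_h'(c)=c^{-\gamma}$ and $\beta_h=\beta$. The shocks in $\Z_0$ keep their given data, and there are no transitions between $\Z_0$ and $\Z_*$. For a small $\ep>0$, put
$$
w=\ep^{7\gamma+2},\qquad \phi=\ep^6w,\qquad E=\gamma\ep/\phi,\qquad V=\beta2^{-\gamma}.
$$
Prices on the side branches will vary on the relative scale $w$, whereas trades will be decided by relative differences in valuations of the much smaller order $\phi$.

For $\theta\in[0,1]$, let $f(\theta)$ be the unique solution in $(0,1)$ of
\begin{equation}
\label{f}
f=V\big(1-(1-\theta)f\big)^{\gamma}.
\end{equation}
The function $f$ is strictly increasing and does not depend on $\ep$. Write $f=f_0+f_1g$, with constants $f_0,f_1>0$ chosen so that $g(0)=-1$ and $g(1/2)=1$.

\paragraph{Agents.} Indices $i$ are taken modulo $3$. We single out a dealer $m$, a partner $j$, and guards $a_i,b_i$. With eight infinitely lived agents, these are eight different agents. Otherwise they are the following ages in one chain:
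$$
a_i=1,\qquad b_i=4\quad\mbox{for all }i,\qquad j=1,\qquad m=A-1 .
$$
In both cases, for each $i$:
\begin{itemize}
\item[($*$)] The positions $m^+,a_i^+,b_i^+,a_{i-1}^{++},b_{i-1}^{++}$ are distinct, and none of them equals $a_{i+1}$, $b_{i+1}$ or $j$. Neither $m$ nor $m^+$ equals $j$, a guard, or one of the next two positions of a guard.
\end{itemize}

\paragraph{Shocks.} There are seven \emph{core} shocks $P,T_i,S_i$ and six \emph{leaves} $L_i,L_i'$. Each of these thirteen shocks $z$ has its own exit shock $F_z$, and there is one absorbing shock $D$. The main path is $P,T_1,T_2,T_0,T_1,\ldots$, and the $S_i$ start the side branches. Table~\ref{tab} describes the core shocks and designates some traders as \emph{active} at each of them. At $T_i$ we call $a_i,b_i$ the new guards and $a_{i-1}^+,b_{i-1}^+$ the old guards.

\begin{table}[ht]
\begin{center}
\renewcommand{\arraystretch}{1.3}
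\begin{tabular}{|c|c|c|c|c|}
\hline
$z$ & $d(z)$ & Successors & Probability of each & Active positions\\ \hline
$P$ & $0$ & $T_1$ & $\ep^2/(4\beta)$ & $m,\ a_0$\\
$T_i$ & $1$ & $T_{i+1},\ S_i$ & $\ep^2/(4\beta)$ & $m,\ a_i,\ b_i,\ a_{i-1}^+,\ b_{i-1}^+$\\
$S_i$ & $1$ & $L_i,\ L_i'$ & $\ep^2E^{-\gamma}/(4\beta V)$ & $a_{i-1}^{++},\ b_{i-1}^{++},\ j$\\ \hline
\end{tabular}
\end{center}
\caption{Core shocks. The remaining probability goes to $F_z$, and $d(F_z)=\ep^2$.}
\label{tab}
\end{table}

A leaf $z$ has $d(z)=0$ and leads to $F_z$ with probability one, where $d(F_z)=1$. Every exit shock leads to $D$, and $d(D)=0$.

\paragraph{Endowments at core shocks and leaves.} The default endowment is $E/\ep^2$ for $m$ and $m^+$, and $E$ for all other positions. It never falls from $h$ to $h^+$. There are two kinds of exceptions.

First, let $\sigma_{a_i}=-1$ and $\sigma_{b_i}=1$. For $h\in\{a_i,b_i\}$, set
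\begin{equation}
\label{tilt}
e_h(T_i)^\gamma=E^\gamma(1+16\sigma_h\ep^2),\qquad
e_{h^+}(S_i)^\gamma=E^\gamma\,\frac{1+16\sigma_h\ep^2}{1+4\sigma_h\ep^4},
\end{equation}
and let $e_{a_0}(P)=e_{a_0}(T_0)$.

Second, write $a,b,j$ for the active positions at $S_i$, and let $\hat e(\omega)=(f_1/(4V\omega))^{1/\gamma}$. Set
\begin{equation}
\label{leafend}
\begin{array}{c}
e_{a^+}(L_i)=e_{j^+}(L_i')=1,\qquad e_{a^+}(L_i')=e_{j^+}(L_i)=\hat e(w),\\[4pt]
e_{b^+}(L_i)=e_{b^+}(L_i')=\hat e(w/2-\phi/4).
\end{array}
\end{equation}
We call $a^+$ the \emph{owner} of $L_i$ and $j^+$ the owner of $L_i'$.

\paragraph{Endowments at the remaining shocks.} Let $z$ be a leaf with owner $k$ and aggregate endowment $Y_z$. At $F_z$, position $k^+$ has endowment $1$, and all other positions have an endowment $e$ so large that $\beta(Y_z/e)^\gamma<f(0)$.

The exits from core shocks are used to calibrate valuations. For a successor $z'$ of a core shock, define the reference marginal value of the tree by
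$$
R_h(z')=\left\{\begin{array}{ll}
(1+\ep^2)\,e_h(z')^{-\gamma}&\mbox{if $z'$ is a core shock,}\\
V&\mbox{if $z'$ is a leaf owned by $h$,}\\
f_0\,e_h(z')^{-\gamma}&\mbox{if $z'$ is any other leaf,}\\
\ep^2e_h(z')^{-\gamma}&\mbox{if $z'$ is an exit shock.}
\end{array}\right.
$$
For each core shock $z$ and each $h\in\J$, choose $e_{h^+}(F_z)$ so that
\begin{equation}
\label{calib}
\frac{\beta e_h(z)^\gamma}{\ep^2}\sum_{z'}\pi(z'|z)R_{h^+}(z')=
\left\{\begin{array}{ll}1+\phi\,r_h(z)&\mbox{if $h$ is active at $z$,}\\ 3/4&\mbox{otherwise.}\end{array}\right.
\end{equation}
Here $r_{a_0}(P)=1/2$; $r_h(T_i)$ is $-1/2$ for new guards and $-1/4$ for old guards; and $r_h(z)=0$ in all other cases.

This choice is possible for small $\ep$. Each of the at most two terms with $z'\ne F_z$ contributes no more than $1/4+o(1)$ to the left-hand side. The exit term, $\beta\pi(F_z|z)(e_h(z)/e_{h^+}(F_z))^\gamma$, must therefore equal a number in $[1/5,2]$. In particular, $e_{h^+}(F_z)$ is at least a constant multiple of $E$. All endowments not yet specified, including all those at $D$, equal $1$.

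\paragraph{Solutions.} A \emph{solution} of the limit economy is a feasible process on the nodes of positive probability that satisfies (\ref{euler}) with $\eta=0$ and has $q$ and all $1/c_h$ bounded. We name nodes after their shocks ($T$-nodes, $S$-nodes, and so on), and write $n_T$ and $n_S$ for the $T$- and $S$-successors of $n$ in Table~\ref{tab}. We use the rescaled variables
$$
Q=q/\ep^2,\qquad U_h=v_h/\ep^2,\qquad \xi_h=\theta_h/\ep,\qquad \xi_h^-=\theta_h^-/\ep,
$$
and measure prices by
$$
x=\frac{Q-1}{w}\ \mbox{ at $S$-nodes},\qquad x=\frac{4(Q-1)}{\ep^2w}\ \mbox{ at $T$-nodes}.
$$
A node is \emph{ready} if it is a $P$-node, or if it is a $T$-node with $\theta^-_{m^+}=1$ and $|x|\ge1/2$. Its \emph{target} $\tau$ is $+1$ in the first case and $-\mathrm{sgn}(x)$ in the second.

Until the end of Section~\ref{sec:alt}, we fix a solution whose initial node is ready. The constants in $O(\cdot)$, and the threshold below which $\ep$ is ``small'', depend only on $\gamma$, $\beta$ and $\I$. They do not depend on the solution or on the node.

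\subsection{Prices and valuations}

\begin{lemma}
\label{lem:leaf}
The price is zero at $D$ and at all exit shocks. At a leaf with owner $k$, we have $\theta_k=1$, $q=f(\theta_k^-)$ and $q\,c_k^{-\gamma}=V$.
\end{lemma}

\begin{proof}
Let $\Psi<\infty$ be the supremum of $q\max_hc_h^{-\gamma}$ over $D$-nodes. At such a node, average consumption is $1$. Either all agents consume $1$, or an agent with the lowest consumption consumes less than his endowment and hence holds the tree. In both cases the maximum is attained by a holder, whose Euler equation gives $q\max_hc_h^{-\gamma}\le\beta\Psi$. Thus $\Psi=0$. The Euler equation of a holder at an exit shock then gives $q=0$ there.

At a leaf, the owner's condition gives $q\ge\beta(c_k/(1+\theta_k))^\gamma\ge Vc_k^\gamma$. Since $c_k\ge1-q$, it follows that $q\ge f(0)$. All other valuations are below $f(0)$ by the choice of endowments at the exit shock. Hence $\theta_k=1$, $q=Vc_k^\gamma$ and $c_k=1-(1-\theta_k^-)q$, which is (\ref{f}).
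\end{proof}

The price at a leaf rises with the owner's wealth, while his own marginal value of the tree stays constant. An agent can therefore raise the valuations of others by buying the tree, almost without lowering his own. This holds for every $\gamma>0$.

\begin{lemma}
\label{lem:bound}
$Q=O(1)$ at all core nodes.
\end{lemma}

\begin{proof}
At a core node, let $\mu_h=(e_h/c_h)^\gamma$ and $M=\max\{1,\max_h\mu_h\}$. Let $\Psi<\infty$ be the supremum of $qM$ over core nodes.

Some holder $h$ has $\mu_h\ge M/2$. Indeed, if $M>1$, the maximizer consumes less than his endowment and is a holder. If $M=1$, take a holder with $\theta_h\ge\theta_h^-$. He has $c_h\le e_h+1$, so $\mu_h\ge1/2$ for small $\ep$. Moreover, if $M>2^\gamma$, then some agent has $c_h<e_h/2$, so that $q>e_h/2\ge1$. Hence $M\le2^\gamma+\Psi$ at every core node.

The Euler equation of the holder just found reads
$$
q\mu_h=\beta e_h^\gamma\sum_{z'}\pi(z'|z)\big(q(nz')+d(z')\big)c_{h^+}(nz')^{-\gamma}.
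$$
By Lemma~\ref{lem:leaf}, consumption is at least the endowment at exit shocks and, except for the owner, at leaves. The corresponding terms, and the owner's term, are therefore $O(\ep^2)$ by (\ref{calib}). Each core successor contributes at most $O(\ep^2)(2\Psi+2^\gamma)$. Thus $\Psi\le O(\ep^2)(1+\Psi)$, and $\Psi=O(\ep^2)$.
\end{proof}

\begin{lemma}
\label{lem:val}
At core nodes, inactive traders have $U_h<Q$ and $\theta_h=0$. The valuations of active traders satisfy the following equations up to errors of order $O(\ep\phi)$. At an $S$-node with active positions $a,b,j$,
\begin{equation}
\label{US}
\begin{array}{c}
U_a=1+wg(\theta_j)+\phi\xi_a^-,\qquad U_j=1+wg(\theta_a),\\[4pt]
U_b=1+(w-\phi/2)\,y+\phi\xi_b^-,\qquad\mbox{where } y=\frac12\big(g(\theta_a)+g(\theta_j)\big).
\end{array}
\end{equation}
At a $T$-node $n$, for the dealer and for each new or old guard $h$,
\begin{equation}
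\label{UT}
U_m=1+\frac{\ep^2}{4}\big(Q(n_T)-1\big)+\frac{\ep^2}{4}\big(Q(n_S)-1\big),\qquad
U_h=U_m+\phi\Big(G_h-\frac{\xi_h}{2}\Big),
\end{equation}
where
$$
G_h=\left\{\begin{array}{ll}\sigma_h\big(x(n_T)+x(n_S)\big)-1/2&\mbox{for a new guard,}\\ \xi_h^--1/4&\mbox{for an old guard.}\end{array}\right.
$$
At a $P$-node $n$,
\begin{equation}
\label{UP}
U_{a_0}=U_m+\phi\Big(G_{a_0}-\frac{\xi_{a_0}}{4}\Big),\qquad\mbox{where } G_{a_0}=\frac12-x(n_T).
\end{equation}
\end{lemma}

\begin{proof}
The valuation $U_h$ is obtained from the left-hand side of (\ref{calib}) by replacing each $R_{h^+}(z')$ with the actual marginal value $(q+d)c_{h^+}^{-\gamma}$ at $nz'$, and multiplying by $(c_h/e_h)^\gamma$. We estimate these changes, using $\gamma/E=\phi/\ep$ and Lemma~\ref{lem:bound}.

At $T$- and $S$-nodes, a position with endowment $E(1+O(\ep^2))$ has $c_h-e_h=\theta_h^-+O(\ep^2)$, and hence
\begin{equation}
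\label{mu}
(c_h/e_h)^{\pm\gamma}=1\pm\phi\xi_h^-+O(\ep\phi).
\end{equation}
The same ratio is $1+O(\ep\phi)$ in three further cases: for $m$ and $m^+$ at core nodes, because their endowment is $E/\ep^2$; for everyone at $P$, where $q+d=O(\ep^2)$; and for everyone at the exit from a core shock, for the same reason. Note also that $\phi\xi_h^-\le\phi/\ep\le\ep^2$. The product of such a term with anything of order $O(\ep^2)$ is $O(\ep\phi)$.

It follows that every term of (\ref{calib}) changes by $o(1)$. For leaves, this is because the owner's term does not change at all, while the other terms are $O(w)$ or $O(E^{-\gamma})$. So $U_h=3/4+o(1)$ for inactive traders and $U_h=1+o(1)$ for active ones, which proves the first claim. By ($*$), new guards therefore arrive at $T$-nodes with no holdings, as does $j$ at $S$-nodes. At the initial node this holds because it is ready.

At an $S$-node, a leaf that the agent will own contributes exactly $1/4$ to the sum. A leaf with owner $k$ at which his endowment is $\hat e(\omega)$ contributes
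$$
\frac{\omega}{f_1}\,f(\theta_k^-)\big(1+O(w^{1/\gamma})\big)=\frac{\omega f_0}{f_1}+\omega\, g(\theta_k^-)+O(\ep\phi),
$$
since $\omega$ is of order $w$ and $w^{1/\gamma}\le\ep^7$. The first summand is the reference value. Inserting (\ref{leafend}), multiplying by (\ref{mu}), and using $w\le\ep^2$ gives (\ref{US}).

At a $T$-node, the branches $n_T$ and $n_S$ carry the weights $\frac14(1+16\sigma_h\ep^2)$ and $\frac14(1+4\sigma_h\ep^4)$ for a new guard, by (\ref{tilt}). By ($*$), both weights are exactly $\frac14$ for the dealer and for the old guards. On each branch, the payoff exceeds its reference value by $\ep^2(Q-1)$. This gives the formula for $U_m$. The extra weights of a new guard add
$$
4\sigma_h\ep^4\big(Q(n_T)-1\big)+\sigma_h\ep^6\big(Q(n_S)-1\big)=\phi\,\sigma_h\big(x(n_T)+x(n_S)\big).
$$
For every guard, (\ref{mu}) adds $\phi\xi_h^-$ at $n$ and subtracts $\phi\xi_h/4$ on each of the two branches. Together with the constants $r_h$, this gives (\ref{UT}). Equation (\ref{UP}) follows in the same way, with one branch and no term in $\xi_h^-$.
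\end{proof}

\subsection{Alternation}
\label{sec:alt}

The next lemma describes the side branch. The traders $a$ and $j$ raise each other's valuations and compete jointly against $b$. Enough wealth in the hands of $a$ or $b$ decides the contest.

\begin{lemma}
\label{lem:side}
At an $S$-node, $|x|\le1+O(\ep)$. Moreover,
$$
\begin{array}{lcl}
x+\xi_a^--2\xi_b^-\ge\phantom{-}1/20&\Longrightarrow& x=\phantom{-}1+O(\ep),\\[2pt]
x+\xi_a^--2\xi_b^-\le-1/20&\Longrightarrow& x=-1+O(\ep).
\end{array}
$$
\end{lemma}

\begin{proof}
Since $\phi/\ep=\ep^5w$, (\ref{US}) gives $U_a-U_j=w\,(g(\theta_j)-g(\theta_a)+O(\ep^5))$. If $\theta_a>\theta_j$, then $a$ is a holder, so $U_a\ge U_j$ and $0\le g(\theta_a)-g(\theta_j)\le O(\ep^5)$. The case $\theta_j>\theta_a$ is symmetric. Thus $g(\theta_a)$ and $g(\theta_j)$ both equal $y+O(\ep^5)$. All three valuations then equal $1+w(y+O(\ep^5))$, so $x=y+O(\ep^5)$. As $0\le\min\{\theta_a,\theta_j\}\le1/2$, we obtain $|x|\le1+O(\ep)$.

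Next, (\ref{US}) gives
$$
\tfrac12(U_a+U_j)-U_b=\tfrac{\phi}{2}\big(x+\xi_a^--2\xi_b^-+O(\ep)\big).
$$
If this is positive, then $\theta_b=0$. Hence $\theta_a+\theta_j=1$, the number $g(1/2)=1$ lies between $g(\theta_a)$ and $g(\theta_j)$, and $x=1+O(\ep)$. If it is negative, then $\theta_a=0$ or $\theta_j=0$, and $x=g(0)+O(\ep)=-1+O(\ep)$.
\end{proof}

\begin{lemma}
\label{lem:main}
At every $T$-node, $x(n)=x(n_S)+O(\ep)$. At $T$- and $P$-nodes, each active guard holds
$$
\xi_h=\nu\max\{G_h,0\}+O(\ep),
$$
where $\nu=2$ at $T$-nodes and $\nu=4$ at $P$-nodes. If $G_h\le-1/5$, then $U_h<Q$ and $\theta_h=0$.
\end{lemma}

\begin{proof}
The price $Q$ is the largest active valuation. By (\ref{UT}), Lemma~\ref{lem:side} and $\xi_h,\xi_h^-\le1/\ep$,
$$
|x(n)-x(n_S)|\le O(\ep^2)\big(1+|x(n_T)|\big).
$$
The supremum of $|x|$ over $T$-nodes is finite. By this inequality it is at most $1+O(\ep)$, and the first claim follows.

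A guard with $\theta_h>0$ has $U_h\ge U_m$, so $\xi_h\le\nu G_h+O(\ep)$ by (\ref{UT}) or (\ref{UP}). For new guards, and for $a_0$ at $P$, this gives $\xi_h\le7$. Old guards thus arrive with $\xi_h^-\le7$ and choose $\xi_h\le14$. Altogether the guards hold $O(\ep)$ of the tree. The dealer holds the rest, and so $Q=U_m$. Then $U_h\le U_m$ gives $\xi_h\ge\nu G_h-O(\ep)$, which proves the formula for $\xi_h$. The last claim is immediate from (\ref{UT}) and (\ref{UP}).
\end{proof}

\begin{lemma}
\label{lem:gap}
Let $n$ be a $T$-node with old guards $a$ and $b$.
\begin{enumerate}
\item If $\xi_b^-=0$, and if $x(n)\ge1/16$ or $\xi_a^-\ge5/6$, then $x(n)=1+O(\ep)$.
\item If $\xi_a^-=0$, and if $x(n)\le-1/16$ or $\xi_b^-\ge5/6$, then $x(n)=-1+O(\ep)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The holdings that the old guards choose at $n$ are the incoming holdings in Lemma~\ref{lem:side} at $n_S$. In part 1, $G_b=-1/4$, so $\xi_b=0$. If $x(n)\ge1/16$, then $x(n_S)\ge1/20$ for small $\ep$. If $\xi_a^-\ge5/6$, then $\xi_a\ge7/6-O(\ep)$, whereas $x(n_S)\ge-1-O(\ep)$. In both cases $x(n_S)+\xi_a-2\xi_b\ge1/20$. Hence $x(n_S)$, and with it $x(n)$, equals $1+O(\ep)$. In part 2, the same steps give $\xi_a=0$ and $x(n_S)+\xi_a-2\xi_b\le-1/20$.
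\end{proof}

Lemma~\ref{lem:gap} leaves a gap in the set of possible prices. The price at which a new guard would be indifferent lies inside this gap. This is what prevents an equilibrium from storing its history in small positive holdings.

\begin{lemma}
\label{lem:alt}
For small $\ep$, let $n$ be a ready node with target $\tau$. Then $v_h(n)<q(n)$ for all $h\in\J\setminus\{m\}$, and $\tau\,x(n_T)>1/2$.
\end{lemma}

\begin{proof}
Inactive traders are covered by Lemma~\ref{lem:val}. Old guards have $G_h=-1/4$ at a ready node and are covered by Lemma~\ref{lem:main}. Let $a$ and $b$ be the new guards, or $a_0$ and $b_0$ if $n$ is a $P$-node. They become the old guards at $n_T$. Write $x'=x(n_T)$.

Suppose that $\tau=1$. If $n$ is a $T$-node, then $x(n)\le-1/2$, and Lemmas~\ref{lem:gap} and \ref{lem:main} give $x(n_S)=-1+O(\ep)$. Therefore
$$
G_a=\tfrac12-x'+O(\ep),\qquad G_b=x'-\tfrac32+O(\ep)\le-\tfrac15 .
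$$
If $n$ is a $P$-node, the same formula holds for $G_a$, and $b$ is inactive. In either case $v_b<q$ and $\xi_b=0$. If $x'<1/16$, then $\xi_a\ge7/8-O(\ep)\ge5/6$. So one of the two hypotheses of part 1 of Lemma~\ref{lem:gap} holds at $n_T$, whatever $x'$ is. Hence $x'=1+O(\ep)$. This gives $G_a\le-1/5$, and so $v_a<q$.

Suppose that $\tau=-1$. Then $x(n)\ge1/2$, so $x(n_S)=1+O(\ep)$ and
$$
G_a=-x'-\tfrac32+O(\ep)\le-\tfrac15,\qquad G_b=x'+\tfrac12+O(\ep).
$$
Thus $v_a<q$ and $\xi_a=0$. If $x'>-1/16$, then $\xi_b\ge5/6$. Part 2 of Lemma~\ref{lem:gap} now gives $x'=-1+O(\ep)$. Hence $G_b\le-1/5$ and $v_b<q$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm1}}

Fix $\ep$ so small that Lemma~\ref{lem:alt} holds. The rescaled price $x$, readiness, targets and the successor $n_T$ are defined in any economy on $\Z$ by the same formulas as before.

\paragraph{Step 1: Uniform bounds.} Consider economies converging to the limit economy, numbers $\eta_k\to0$, and an $\eta_k$-equilibrium of the $k$-th economy. For large $k$, there are common bounds $Y$ on aggregate resources and $\underline e$ on endowments, and constants $\lambda<1$ and $K$ with $(1+\eta_k)\beta_h\le\lambda$ and $u_h'(\underline e)Y\le K$.

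Let $W_h=\theta_hq\,u_h'(c_h)$. At each immediate successor of $n$, (\ref{budget}) gives
$$
\theta_h(n)\,(q+d)\,u'_{h^+}(c_{h^+})=(c_{h^+}-e_{h^+})\,u'_{h^+}(c_{h^+})+W_{h^+}\le K+\sup W .
$$
By (\ref{euler}), $W_h(n)\le\lambda(K+\sup W)$. Since $\sup W$ is finite, it is at most $B=\lambda K/(1-\lambda)$. Some agent holds at least $1/|\I|$ of the tree, so $q\le|\I|B/\min_hu_h'(Y)$. Also, $(e_h-c_h)u_h'(c_h)\le W_h\le B$. Choose $\underline c<\underline e/2$ with $\underline e\,\underline c^{-\gamma}>4B$. For large $k$ we have $u_h'(\underline c)\ge\underline c^{-\gamma}/2$, and therefore $c_h\ge\underline c$. Prices are thus uniformly bounded, and consumption lies in $[\underline c,Y]$.

\paragraph{Step 2: Nearby economies.} We claim that there are an open neighborhood of the limit economy and an $\eta>0$ such that, in every $\eta$-equilibrium of every economy in the neighborhood, every ready node $n$ with target $\tau$ satisfies
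\begin{equation}
\label{step}
\theta_m(n)=1\qquad\mbox{and}\qquad\tau\,x(n_T)>1/2 .
\end{equation}

Suppose not. Then there is a sequence as in Step 1, with a ready node violating (\ref{step}) in each equilibrium. Passing to a subsequence, these nodes have the same shock and the same target. Take them as initial nodes, so that the continuation processes are defined on one countable tree. By Step 1 and a diagonal argument, a subsequence converges at every node. The valuations converge as well, since marginal utilities converge uniformly on $[\underline c,Y]$. If $\theta_h>0$ in the limit, then $\theta_h>0$ for large $k$, so both parts of (\ref{euler}) hold in the limit with $\eta=0$.

The limit process, restricted to the nodes of positive probability, is therefore a solution of the limit economy. Its initial node is ready with target $\tau$, because this is a closed condition. The inequalities in Lemma~\ref{lem:alt} are strict. For large $k$, we thus have $\tau x(n_T)>1/2$, and $(1+\eta_k)v_h<q$ for all traders $h\neq m$. By (\ref{euler}) these traders hold nothing, so (\ref{step}) holds. This contradiction proves the claim.

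Let ${\mathbf O}$ be the set of economies in the neighborhood, and put $\Delta=\ep^4w/4$.

\paragraph{Step 3: Infinite memory.} Take an $\eta$-equilibrium of an economy in ${\mathbf O}$ and any node $n$. Let $n_0=nP$ and $n_t=(n_{t-1})_T$ for $t\ge1$. These nodes have positive probability by Assumption~\ref{ass1}. The node $n_0$ is ready, whatever the portfolios are. By (\ref{step}) and induction, all $n_t$ are ready, and for $t\ge1$,
$$
\theta^-_{m^+}(n_t)=1,\qquad z(n_t)=T_{t\bmod3},\qquad(-1)^{t-1}x(n_t)>1/2 .
$$
Along this path the state has period three, while the sign of $x$ has period two. The nodes $n_{\ell+1}$ and $n_{\ell+4}$ therefore share their last $\ell+1$ states, and their values of $x$ differ by more than $1$. Since $q=\ep^2+\Delta x$ at $T$-nodes, this proves part 1.

\paragraph{Step 4: Rare shocks.} In the limit economy, replace every zero dividend by $\rho>0$. Mix each row of $\pi$ with the uniform distribution on $\Z$, giving the latter the weight $\rho$ for shocks in $\Z_*$ and $\rho^2$ for shocks in $\Z_0$. The result satisfies Assumption~\ref{ass1} and lies in ${\mathbf O}$ for small $\rho$. If $\Z_0\ne\emptyset$, the chain leaves $\Z_*$ with probability at least $\rho/|\Z|$ and enters it with probability at most $\rho^2$. The stationary probability of $\Z_*$ is then at most $\rho|\Z|$. Taking $\rho$ small proves part 2. \hfill$\Box$

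\section{Forecast errors in an OLG economy}
\label{sec:olg}

Suppose now that all agents are finitely lived. With a single chain, our economies are special cases of the OLG model of \cite{ks21}.

A \emph{forecasting rule} with memory $\ell$ is an arbitrary function that assigns a price $\tilde q$ and positive consumption levels $\tilde c_h$ to the last $\ell+1$ states of a node (to its whole history, at dates before $\ell$). A \emph{temporary equilibrium process} for this rule is a feasible process that satisfies (\ref{euler}) with $\eta=0$ when next period's price and consumption in $v_h$ are replaced by their forecasts. Its \emph{error} is the supremum of $|\tilde q-q|$ and $|\tilde c_h-c_h|$ over all nodes and positions.

\begin{theorem}
\label{thm2}
For each OLG economy in ${\mathbf O}$ there is a $\zeta>0$ such that every temporary equilibrium process, for every forecasting rule of any finite memory, has error at least $\zeta$.
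\end{theorem}

\begin{proof}
Consider a process with error below $\zeta$. We first show, by backward induction on age, that for small $\zeta$ there are bounds $c_h\ge\underline c_h>0$ and $\theta_hq\le B_h$ that depend only on the economy. At the last age, $\theta_h=0$ and $c_h\ge\underline e$. Given the bounds for $h^+$, let $\zeta\le\min\{1,\underline c_{h^+}/2\}$. By (\ref{budget}), next period's payoff from the holding $\theta_h$ is at most $Y+B_{h^+}$. The first-order condition then gives
$$
(e_h-c_h)\,u_h'(c_h)\le\theta_hq\,u_h'(c_h)\le(Y+B_{h^+}+1)\,u'_{h^+}(\underline c_{h^+}/2).
$$
The Inada condition yields $\underline c_h$, and $u_h'(c_h)\ge u_h'(Y)$ yields $B_h$. The same inequality bounds $\theta_hq\,u_h'(c_h)$.

Consumption thus lies in a fixed compact subset of $(0,\infty)$, and $q+d\ge\min_zd(z)>0$. For small $\zeta$, each forecast of $(q+d)u_h'(c_h)$ is therefore within a factor $1+\eta$ of its realized value, and the process is an $\eta$-equilibrium. By Theorem~\ref{thm1}, there are two nodes with the same forecast whose prices differ by more than $\Delta$. This is impossible if $\zeta\le\Delta/2$. None of the restrictions on $\zeta$ involves the rule or its memory.
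\end{proof}

A USJE generates a temporary equilibrium process with $\ell=0$ on its invariant set of states. By definition, its forecast errors there are bounded by the errors of its best uniform approximations.\footnote{\cite{ks21} truncate forecasts of consumption at aggregate resources and at a small positive level. If this level is below the bounds $\underline c_h$ in the proof, truncation does not increase any error.} Theorem~\ref{thm2} therefore gives a positive lower bound on the largest of these approximation errors, and the bound is the same for every family of basis functions. In these economies the agents' mistakes come from the information on which they condition, and no amount of computing power removes them.

\section{Conclusion}
\label{sec:con}

In the standard asset pricing model with short-sale constraints, recursive equilibria do not exist generically, whether lives are finite or infinite. The failure is compatible with identical logarithmic preferences, it persists with any finite number of lagged states, and it can be caused by arbitrarily rare shocks. The familiar enlargement of the state by past prices and allocations therefore cannot be replaced by longer histories of portfolios and shocks, even for generic fundamentals.

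The result is qualitative. The gap $\Delta$ in our construction is very small, we have no estimate of the size of ${\mathbf O}$, and we make no claim about the size of errors in calibrated models. The proof also relies on binding constraints and on the finiteness of the set of shocks. It does not decide generic existence for infinitely lived agents whose constraints never bind, for economies smaller than those of Assumption~\ref{ass2}, or for economies with an atomless public signal.

\end{document}
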